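# Saddle points need not be dense in the Julia set of a complex Hénon map

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $b\in\mathbb C$ with $|b|\ne0,1$ we construct a Hénon map $(x,y)\mapsto(P(x)-by,x)$ whose Julia set $J$ is strictly larger than the closure $J^*$ of its saddle periodic points. This answers the question whether $J=J^*$ in the negative. The same construction gives Hénon maps that have a Euclidean ball as a wandering Fatou component.

## 1. Introduction

Let $f(x,y)=(P(x)-by,x)$, where $P$ is a polynomial of degree $d\ge2$ and $b\neq0$ is the Jacobian. Let $K^+$ and $K^-$ be the sets of points with bounded forward and backward orbit. Put $J^\pm=\partial K^\pm$ and $J=J^+\cap J^-$. The support $J^*\subset J$ of the measure of maximal entropy is the closure of the saddle periodic points [BLS].

Whether $J=J^*$ always holds is one of the basic open questions about these maps. It motivates Valenzuela-Henríquez's study of critical points and dominated splitting [V]. The main known results are positive.

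- $J=J^*$ if $f$ is hyperbolic on $J$ (Bedford–Smillie [BS]), or only on $J^*$ (Dujardin [D1]).
- If $|b|<d^{-2}$, then $J=J^*$ when $J$ has a dominated splitting (Lyubich–Peters [LP]). Under the same bound it suffices that $J^*$ has a dominated splitting, or that $f$ is quasi-hyperbolic (Guerini–Peters [GP]).
- If $|b|<1$, every invariant probability measure on $J$ is supported in $J^*$ (Dujardin [D2]).

We show that equality fails in general.

**Theorem A.** *For every $b\in\mathbb C$ with $|b|\neq0,1$ there is a polynomial $P$ such that $f(x,y)=(P(x)-by,x)$ satisfies $J\ne J^*$. More precisely, if $|b|<1$, one can arrange that for some open ball $\mathbb B$,*
$$\emptyset\neq J^-\cap\mathbb B\subset J^+\qquad\text{and}\qquad J^*\cap\mathbb B=\emptyset .$$

Berger and Biebler [BB] proved that Hénon maps can have wandering Fatou components. Boc Thaler [BT] realized the ball as a wandering component of a transcendental automorphism. Our construction prescribes the component for a polynomial automorphism.

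**Theorem B.** *Let $0<|b|<1$ and let $E\subset\mathbb C^2$ be a nonempty compact polynomially convex set. There are a polynomial $P$ and a translate $E'$ of $E$ such that $E'\subset K^+$ and $\partial E'\subset J^+$. Every component of the interior of $E'$ is then a bounded wandering Fatou component. In particular, a Euclidean ball can be a Fatou component of a Hénon map.*

The degree of $P$ is large and we do not estimate it. The case $|b|=1$ is not treated.

**Method.** As in [CV, BB], we follow a small set through an infinite chain of near-tangencies, adjusting finitely many parameters along the way. In [BB] the rescaled return maps become one-dimensional. We choose the return times so that they are close to the *volume-preserving* maps
$$H_{\alpha,c}(z,z')=(\alpha z^2+c-z',\,z),$$
although $f$ is dissipative. We show that the sequence $(\alpha_k,c_k)$ can be steered well enough to approximate any volume-preserving polynomial automorphism. This lets us keep a whole piece of $J^-$ in the chain forever, while expelling points arbitrarily close to it.

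Other ideas we borrow are Buzzard's construction of robust tangencies by Runge approximation [Bu], the recurrent compact sets of Moreira–Yoccoz [MY], the implicit formalism of Palis–Yoccoz [PY], Turaev's use of compositions of Hénon maps to obtain universal dynamics [T], and the push-out method of Andersén–Lempert theory [F, FGS].

**Standard facts** [FM, BS, FS]. The set $K^+\cap K^-$ is compact. The forward iterates are equicontinuous at every interior point of $K^+$. The set $K^-$ is the zero set of a continuous plurisubharmonic function $G^-\ge0$, so its intersection with a closed ball is polynomially convex. In a family of fixed degree, $G^-$ is jointly continuous in the point and the parameter. If $|b|<1$, then $K^-$ has empty interior, so $K^-=J^-$.

Until the last section we assume $0<|b|<1$. All norms are maximum norms.

## 2. A family with many robust tangencies

### 2.1. An affine model

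Let $\mathbb D$ be the unit disc and $S=\{|\operatorname{Re}x|<\frac14,\ |\operatorname{Im}x|<\frac14\}$. Take an alphabet of four letters and fix one letter $a_*$. Attach to the letters $a$ the four points $\hat x_a=(\pm1\pm i)/8$ and the four points $\hat y_a=\pm\frac12\pm\frac i4$.

No two perpendicular real lines cover all the $\hat y_a$. By compactness there is $\theta\in(0,1)$ such that, for any two perpendicular lines, some $\hat y_a$ is at distance greater than $\theta$ from both. Fix an integer $r\ge6$ so large that
$$\beta:=b^{2r}\quad\text{satisfies}\quad|\beta|<\theta,\qquad\kappa:=\log(1/|\beta|)\ge10 .$$
For $0<\rho\le\frac12$ put $\phi_a(x)=\hat x_a+\rho x$ and $\psi_a(y)=\hat y_a+\beta\rho y$. Define *moves* on pairs $(\omega,\tau)\in\mathbb C^2$ by
$$\mathsf S_a(\omega,\tau)=(\phi_a^{-1}(\omega),\tau/\rho),\qquad \mathsf U_a(\omega,\tau)=(\omega+\tau\hat y_a,\beta\rho\tau).$$
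Let $\mathcal K$ be the compact set $\{|b\beta|/40\le|\tau|\le\frac18,\ \omega+\tau\mathbb D\subset S\}$.

**Lemma 1.** *If $\rho$ is close enough to $\frac12$, every point of $\mathcal K$ is sent into a fixed compact subset of $\operatorname{int}\mathcal K$ by a nonempty sequence of moves of bounded length.*

*Proof.* By compactness it suffices to take $\rho=\frac12$ and send each point of $\mathcal K$ into $\operatorname{int}\mathcal K$. Choose $m\ge0$ with $\frac1{16}<2^m|\tau|\le\frac18$. The images of $S$ under the $m$-fold compositions of the $\phi_a$ are the cells of a grid of mesh $2^{-m-1}\ge4|\tau|$.

Choose $a$ so that $\omega+\tau\hat y_a$ is at distance greater than $\theta|\tau|$ from the horizontal and the vertical grid line nearest to $\omega$. Its distance from every other grid line is at least $|\tau|$. Apply $\mathsf U_a$, and then the $m$ moves $\mathsf S$ that take the cell of this point onto $S$. The resulting pair satisfies
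$$\omega'\in S,\qquad\operatorname{dist}(\omega',\partial S)>\theta/16,\qquad|\beta|/32<|\tau'|\le|\beta|/16 .$$
So it lies in $\operatorname{int}\mathcal K$. ∎

Fix such a $\rho\in(0.49,0.5)$. Fix a slightly larger concentric open square $S^+$ such that the sets $\phi_a(\overline{S^+})$ are disjoint and lie in $S\setminus\{0\}$. Put
$$\gamma=\min\big(2^{-12},\tfrac1{10\kappa}\big),$$
and fix an integer $N>11$ with $3(2/3)^{N-1}\le\gamma/2$. Choose open discs $D_1,\dots,D_N$ with centers $d_i$, whose concentric doubles $2D_i$ have disjoint closures in $S\setminus\bigcup_a\phi_a(\overline{S^+})$.

### 2.2. Realization by Hénon maps

**Lemma 2.** *For every $\epsilon>0$ there are polynomials $P_t=P+\sum_{i=1}^Nt_iP^{(i)}$, with $\deg P>\deg P^{(i)}$, such that $f_t(x,y)=(P_t(x)-by,x)$ satisfies, for $\|t\|\le1$,*
$$\|f_t^{2r}(x,y)-(\phi_a^{-1}(x),\psi_a(y))\|<\epsilon\quad\text{on }\phi_a(S^+)\times2\mathbb D,$$
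$$|P_t(x)-(x-d_i)^2-b\hat y_{a_*}-t_i|<\epsilon\quad\text{on }2D_i .$$

*Proof.* Write $h_g(x,y)=(g(x)-by,x)$. Then
$$h_0\circ h_g=-b\,(x,\ y-g(x)/b),\qquad h_g\circ h_0=-b\,(x-g(-by)/b,\ y).$$
Every affine map of Jacobian one is a product of six affine shears. Since $r\geq6$, the map $(\phi_a^{-1},\psi_a)$, whose Jacobian is $b^{2r}$, is a composition of $2r$ maps $h_g$ with $g$ affine. It therefore has the form $(u_0,u_{-1})\mapsto(u_{2r},u_{2r-1})$, where $u_{j+1}=g_{a,j}(u_j)-bu_{j-1}$.

Adding constants to $u_1,\dots,u_{2r-2}$ preserves this form. Choose the constants so that, on $\phi_a(S^+)\times2\mathbb D$, these variables range in closed discs far from the origin and from each other, for all $a$ and $j$. The remaining arguments $u_0$ and $u_{2r-1}$ lie in $\phi_a(\overline{S^+})$ and $\psi_a(2\overline{\mathbb D})$.

All these sets, together with the closures of the $2D_i$, are disjoint compact convex sets. Apply Runge's theorem on neighborhoods of them. We get $P$ close to each $g_{a,j}$ and to each $(x-d_i)^2+b\hat y_{a_*}$ on the corresponding set. We also get $P^{(i)}$ close to $1$ on $2D_i$ and close to $0$ on the other sets. Finally add to $P$ a tiny monomial of high degree. ∎

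We fix this family with $\epsilon$ sufficiently small, and let $T=\{\|t\|<\frac18\}$. Constants in $O(\cdot)$ depend only on the choices made in §2.1. The functions $X_w,Y_w$ below extend holomorphically, with the same bounds, to a fixed neighborhood of the closure of $S\times\mathbb D\times T$. Hence bounds on them pass to their derivatives by Cauchy's estimates. We usually omit $t$.

### 2.3. Itineraries

A point $p$ *has itinerary* $w=a_1\dots a_n$ if $f^{2r(l-1)}(p)\in\phi_{a_l}(S^+)\times\mathbb D$ for $1\le l\le n$. We write $|w|=n$.

**Lemma 3.** *For $(x,y)\in S\times\mathbb D$ there is a unique point $(X_w(x,y),y)$ with itinerary $w$ whose image under $f^{2rn}$ has the form $(x,Y_w(x,y))$. The functions $X_w,Y_w$ are holomorphic in $(x,y,t)$. With $A_w=\partial_xX_w$, we have:*

(a) $X_w=\phi_{a_1}\circ\dots\circ\phi_{a_n}(x)+O(\epsilon)$ *and* $Y_w=\psi_{a_n}\circ\dots\circ\psi_{a_1}(y)+O(\epsilon)$;

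(b) $\partial_yY_w=\beta^nA_w$;

(c) $e^{-0.8n}\le|A_w|\le e^{-0.6n}$, $\ \nabla_{x,y}\log A_w=O(\epsilon)$, *and* $\nabla_t\log A_w=O(n)$;

(d) *for fixed $t$, $A_{ww'}=A_wA_{w'}(1+O(\epsilon))$, wherever the three functions are evaluated.*

*Proof.* For one letter, existence, uniqueness and (a) follow from Rouché's theorem. In general the orbit $(x_l,y_l)$ must solve
$$x_{l-1}=X_{a_l}(x_l,y_{l-1}),\qquad y_l=Y_{a_l}(x_l,y_{l-1}),\qquad x_n=x,\quad y_0=y.$$
This is a fixed point problem for a contraction of ratio $0.6$ that is $O(\epsilon)$-close to the affine one. This gives existence, uniqueness and (a). Each equation links only adjacent indices, so
$$\nabla_{x,y}(x_l,y_l)=O(0.6^{\min(l,n-l)}).$$
The Jacobian of $f^{2rn}$ equals $\partial_yY_w/\partial_xX_w$, which gives (b).

For a concatenation with intermediate point $(x^*,y^*)$ we have
$$X_{ww'}(x,y)=X_w(x^*,y),\qquad Y_{ww'}(x,y)=Y_{w'}(x,y^*),\tag{1}$$
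where $x^*=X_{w'}(x,y^*)$ and $y^*=Y_w(x^*,y)$. Differentiating gives $A_{ww'}=A_wA_{w'}/(1-\partial_yX_{w'}\,\partial_xY_w)$ along the orbit. Hence
$$A_w=\prod_{l=1}^n\frac{A_{a_l}(x_l,y_{l-1})}{1-\partial_yX_{a_l}(x_l,y_{l-1})\,\partial_xY_{a_1\dots a_{l-1}}(x_{l-1},y)},$$
where for the empty word $X=x$ and $Y=y$. Each factor is $\rho\,e^{O(\epsilon)}$, which gives the first and last bounds in (c).

By (b), $\partial_y\partial_xY_{a_1\dots a_{l-1}}=O(0.6^l)$. So the logarithm of the $l$-th factor has $(x,y)$-gradient $O(\epsilon\,0.6^{\min(l,n-l)})$. Summing over $l$ completes (c), and (d) follows. ∎

### 2.4. Near-tangencies of logarithmic length

Fix $t\in T$ and $i\le N$. For words $u,s$ and $(x,y)\in S\times\mathbb D$, consider the function
$$\xi\mapsto P_t(\xi)-bY_u(\xi,y)-X_s(x,\xi),\qquad\xi\in D_i .$$
It is $O(\epsilon)$-close in $C^2$ to $(\xi-d_i)^2$ plus a constant. So it has exactly one critical point. Call its critical value $\Delta_{u,s}(x,y)$.

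The critical values of two such functions differ by at most the uniform distance between the functions. To see this, differentiate the critical value along the segment joining them.

**Lemma 4.** *For every $\delta\in(0,1)$ there are words $u,s$ of length at most $2\log(1/\delta)+O(1)$ such that $|\Delta_{w,w'}|\le\delta$ on $S\times\mathbb D$ whenever $w$ ends with $u$ and $w'$ begins with $s$.*

*Proof.* To a pair $(u,s)$ attach
$$A=A_s(0,0),\qquad\omega=\Delta_{u,s}(0,0)/A,\qquad\tau=-b\,\partial_yY_u(0,0)/A .$$
We have $\partial_x\Delta_{u,s}=-A_s$ and $\partial_y\Delta_{u,s}=-b\,\partial_yY_u$, evaluated at the critical point. So, while $(\omega,\tau)$ stays bounded, Lemma 3 and (1) give
$$\Delta_{u,s}(x,y)=A\,(\omega+\tau y-x+O(\epsilon)),$$
$$\Delta_{u,sa}(x,y)=\Delta_{u,s}(\phi_a(x),y)+O(\epsilon A),\qquad\Delta_{au,s}(x,y)=\Delta_{u,s}(x,\psi_a(y))+O(\epsilon A).$$
Thus, up to $O(\epsilon)$, appending $a$ to $s$ acts on $(\omega,\tau)$ as $\mathsf S_a$, and prepending $a$ to $u$ acts as $\mathsf U_a$.

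For $u=a_*$ and $s$ empty, $(\omega,\tau)=(t_i,-b\beta\rho)+O(\epsilon)$ lies in $\mathcal K$. By Lemma 1 we can lengthen the pair indefinitely, by boundedly many letters at a time, returning to $\mathcal K$ each time. At these returns $|\tau|$ is bounded below, so $|u|\le|s|+O(1)$. In particular $|s|\to\infty$.

At these returns we also have $\Delta_{u,s}=O(A)$. By (1), $\Delta_{w,w'}=O(A)=O(e^{-0.6|s|})$ for all $w,w'$ as in the statement. Stop at the first return for which this bound is at most $\delta$. ∎

## 3. Chains of folds

A *configuration* $\mathcal C$ consists of a parameter $t\in T$ and nonempty words $w_0,w_1,\dots$. Extend the notation $D_k,d_k,t_k$ to all $k\ge1$ with period $N$. Put $n_0=0$ and $n_{k+1}=n_k+2r|w_k|+1$. For $p\in\mathbb C^2$ let $\xi_k(p)$ be the second coordinate of $f^{n_k}(p)$.

We say that $p$ *follows $\mathcal C$ up to $k$* if, for $0\le j\le k$, the point $f^{n_j}(p)$ has itinerary $w_j$ and $\xi_{j+1}(p)\in D_{j+1}$. This condition is open in $(p,t)$. It implies
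$$f^{n_j}(p)=(X_{w_j}(\xi_{j+1},\xi_j),\xi_j),\qquad f^{n_{j+1}-1}(p)=(\xi_{j+1},Y_{w_j}(\xi_{j+1},\xi_j)).\tag2$$
For $k\ge1$ define
$$F_k(\xi_{k-1},\xi_k,\xi_{k+1})=P_t(\xi_k)-bY_{w_{k-1}}(\xi_k,\xi_{k-1})-X_{w_k}(\xi_{k+1},\xi_k).$$
A point that follows $\mathcal C$ up to $k-1$ follows it up to $k$ exactly when $F_k(\xi_{k-1},\xi_k,\cdot)$ has a zero in $D_{k+1}$. That zero is then $\xi_{k+1}$.

**Centers.** The functions $Y_{a_*^n}(x,0)$ converge to a function $\upsilon_t(x)$, holomorphic in $(x,t)$ and constant up to $O(\epsilon)$. Points of its graph over $S$ have bounded backward orbits, so this graph lies in $K^-$.

Define the *centers* $\zeta_0\in\mathbb D$ and $\zeta_k\in D_k$ by
$$\zeta_0=\upsilon_t(X_{w_0}(\zeta_1,\zeta_0)),\qquad\partial_{\xi_k}F_k(\zeta_{k-1},\zeta_k,\zeta_{k+1})=0\quad(k\ge1).\tag3$$
Since $\partial_{\xi_k}F_k=2(\xi_k-d_k)+O(\epsilon)$ in $C^2$, this is a fixed point problem for a contraction of ratio $O(\epsilon)$ in the supremum norm. It has a unique solution, holomorphic in $t$, and $\zeta_k=d_k+O(\epsilon)$ for $k\ge1$. Evaluating at the centers, set
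$$V_k=F_k,\qquad q_k=\tfrac12\partial^2_{\xi_k}F_k=1+O(\epsilon),\qquad A_k=A_{w_k}(\zeta_{k+1},\zeta_k),\qquad B_k=b\beta^{|w_k|}A_k .$$
Note that $V_k=\Delta_{w_{k-1},w_k}(\zeta_{k+1},\zeta_{k-1})$, computed in the disc $D_k$.

**Rescaling.** Let $L_0$ be a large constant, chosen after all the constants above. Put $\ell_0=e^{-L_0}$, $\nu_0=\ell_0^2$, $q_0=1$, and
$$\ell_{k+1}=\frac{\nu_k}{A_k},\qquad\nu_{k+1}=B_k\ell_k,\qquad\alpha_k=\frac{q_k\ell_k^2}{\nu_k},\qquad c_k=\frac{V_k}{\nu_k},\qquad L_k=\log\frac1{|\ell_k|}.$$
Write $\xi_k=\zeta_k+\ell_kz_k$ and $\Phi_k(p)=(z_{k+1},z_k)$. Taylor's formula and Lemma 3(b),(c) give, on the whole domain of $F_k$,
$$F_k/\nu_k=c_k+\alpha_kz_k^2(1+e_1)-z_{k-1}(1+e_2)-z_{k+1}(1+e_3),\tag4$$
where $|e_i|\le\frac1{200}\max_{|j-k|\le1}|\xi_j-\zeta_j|\le0.01$.

Put $\lambda_k=\log(1/|A_k|)$, so that $0.6|w_k|\le\lambda_k\le0.8|w_k|$. The definitions give
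$$\begin{aligned}\log|\alpha_{k+1}|+2\log|\alpha_k|&=3\lambda_k+\kappa|w_k|-3L_k+O(1),\\ L_{k+1}&=2L_k-\lambda_k+\log|\alpha_k|+O(1).\end{aligned}\tag5$$

Set
$$C_0=e^{\kappa+4},\qquad M=10C_0,\qquad\mu_k=\exp\!\big(-\tfrac\gamma3(3/2)^kL_0\big).$$
Call $\mathcal C$ *controlled up to $k$* if $M^{-j}<|\alpha_j|<M^j$ and $|c_j|<M^j$ for $1\le j\le k$. Call it *controlled* if this holds for all $k$.

**Lemma 5.** *If $\mathcal C$ is controlled up to $k$, then for $j<k$*
$$\tfrac32L_j\le L_{j+1}\le(2-\tfrac1\kappa)L_j,\qquad 2L_j/\kappa\le|w_j|\le3L_j/\kappa .$$
*Moreover $e^{-3L_j}\le|\nu_j|\le e^{-L_j}$ for $j\le k$.*

*Proof.* Suppose inductively that $L_j\ge(3/2)^jL_0$. Then terms of size $O(j+1)$ are an arbitrarily small fraction of $L_j$, uniformly in $j$, once $L_0$ is large. By (5), $3\lambda_j+\kappa|w_j|=3L_j+O(j+1)$. As $\kappa\geq10$, this gives the bounds on $|w_j|$. Hence $1.2L_j/\kappa\le\lambda_j\le2.4L_j/\kappa$, and (5) gives the bounds on $L_{j+1}$. Finally, $\log|\nu_j|=-2L_j+O(j+1)$. ∎

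**Lemma 6.** *Let $\mathcal C$ be controlled. If $p$ follows $\mathcal C$ up to $k-1$ and $\|\Phi_{k-1}(p)\|\le M^k$, then $p$ follows $\mathcal C$ up to $k$, and*
$$\|\Phi_k(p)-H_{\alpha_k,c_k}(\Phi_{k-1}(p))\|\le\mu_k .$$

*Proof.* Let $z_{k+1}$ range over the disc of radius $\mu_k$ about $\alpha_kz_k^2+c_k-z_{k-1}$. There $|z_{k+1}|\le4M^{3k}$, so $\xi_{k+1}\in D_{k+1}$. The terms of (4) involving the $e_i$ total $O(M^{6k}e^{-L_{k-1}})$, which is less than $\mu_k$. Apply Rouché's theorem. ∎

## 4. Steering the rescaled maps

We need two perturbation estimates.

**(P1)** Suppose two configurations have the same $t,w_0,\dots,w_{k-1}$, and their words $w_k$ share a prefix $s$. Then their values of $\zeta_j,V_j,q_j$ for $j\le k$, and of $\log A_j$ for $j<k$, differ by $O(e^{-0.6|s|})$.

Indeed, by (1), both functions $X_{w_k}(\zeta_{k+1},\cdot)$ equal $X_s(0,\cdot)+O(e^{-0.6|s|})$. This is the only difference between the two contracting systems (3) for $\zeta_0,\dots,\zeta_k$.

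**(P2)** For fixed words, the $t$-gradients of $\zeta_j$, $q_j$ and $V_j-t_j$ are $O(\epsilon)$, and that of $\log A_j$ is $O(|w_j|)$.

This follows from Lemmas 2 and 3. Consequently we can give prescribed small increments to any $N$ or fewer consecutive values $V_j$, by changing $t$ by at most twice the largest increment.

Call $\mathcal C$ *$k$-ready* if it is controlled up to $k$, $\|t\|<\frac1{16}$, and $|w_k|\ge2\gamma L_k$.

**Lemma 7.** *On a $k$-ready configuration one can perform either of the following operations.*

- **Extension.** *Given $\sigma\in[M^{-k-1},M^{k+1}]$, change $t,w_k,w_{k+1}$ so that*
$$\sigma/C_0\le|\alpha_{k+1}|\le C_0\sigma,\qquad c_{k+1}=0,\qquad|w_{k+1}|\ge L_{k+1}.$$
- **Tuning** ($k\ge11$). *Given numbers $|c_j^*|\le M^j$ for $k-10\le j\le k$, change $t$ so that $|c_j-c_j^*|\le\mu_k$ for these $j$.*

*In both cases $t$ changes by at most $\mu_k$. So do $\zeta_j$, $\log\ell_j$, $\log\alpha_j$ and $c_j$ for all $j\le k$, except for the tuned $c_j$.*

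*Proof.* Put $\delta=e^{-\gamma L_k}$.

*Extension.* Let $s_0$ be the prefix of $w_k$ of length $\lceil2\gamma L_k\rceil$. Apply Lemma 4 to $t$, the disc $D_{k+1}$ and $\delta$, obtaining words $u,s$. Replace $w_{k+1}$ by a word that begins with $s$ and has length at least $3L_k$. Replace $w_k$ by $s_0a_*^nu$. For every $n\geq0$ we then have $|V_{k+1}|\le\delta$, and the quantities in (P1) have changed by $O(\delta)$.

For $n=0$ we have $|w_k|\le5\gamma L_k$, so (5) gives $|\alpha_{k+1}|\le e^{-2L_k}<\sigma$. Now
$$\alpha_{k+1}=\frac{q_{k+1}\nu_k^2}{A_k^2B_k\ell_k},$$
and $q_{k+1},\nu_k,\ell_k$ are independent of $n$ up to factors close to $1$. By Lemma 3(d), increasing $n$ by one increases $\log|\alpha_{k+1}|$ by an amount in $[\kappa,\kappa+3]$. Take the first $n$ with $|\alpha_{k+1}|\ge\sigma$. Then $|\alpha_{k+1}|\le e^{\kappa+3}\sigma$, and $|w_k|=O(L_k)$ by (5).

Using (P2), change $t$ by $O(\delta)$ so that $V_{k+1}=0$ and the $V_j$ with $\max(1,k+2-N)\le j\le k$ regain their original values.

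*Tuning.* For $k-10\le j\le k$, Lemma 5 gives
$$|\nu_jc_j^*-V_j|\le2M^k\exp(-2^{-10}L_k)\le\delta .$$
Using (P2), change $t$ by $O(\delta)$ so that these $V_j$ become $\nu_jc_j^*$, with the original $\nu_j$. Keep the other $V_j$ with $k-N<j\le k$ unchanged.

*Size of the changes.* In both cases $t$ and the $\zeta_j,q_j,V_j$ with $j\le k$ change by $O(\delta)$. Up to constants, $\log\ell_j$ and $\log\nu_j$ are signed sums of the $\log A_i$ with $i<j$. By Lemma 5, $\sum_{i<k}|w_i|=O(L_k)$. So $\log\ell_j$, $\log\nu_j$ and $\log\alpha_j$ change by $O(L_k\delta)$. In an extension, the final change of $t$ likewise alters $\log\alpha_{k+1}$ by $O(L_k\delta)$, so the stated bounds on $\alpha_{k+1}$ hold. The bound on $|w_{k+1}|$ follows from (5).

If $V_j$ was prescribed, the error in $c_j=V_j/\nu_j$ is $O(M^kL_k\delta)$. If it was not, then $j\le k+1-N$, and the choice of $N$ gives
$$|\nu_j|\ge e^{-3L_j}\ge\delta^{1/2}.$$
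So the error in $c_j$ is $O(M^kL_k\delta+\delta^{1/2})$. For $L_0$ large, all these errors are at most $\delta^{1/3}\le\mu_k$. ∎

To *steer from stage $k$*, start from a $k$-ready configuration. Perform one extension at each stage $k,k+1,\dots$, each preceded by at most one tuning. This is possible as long as control and the bound $\|t\|<\frac1{16}$ are maintained.

Each word changes at most twice and $t$ converges, so there is a limit configuration. By (P1) and (P2), its data are the limits of the successive data. The errors made from stage $l$ on total at most $3\mu_l$. So for $j>k$, the final $|\alpha_j|$ is within a factor $2C_0$ of the requested $\sigma$. The final $c_j$ is within $3\mu_j$ of its requested value, which is $0$ unless it was tuned.

Call a configuration *tame* if it is controlled, $\|t\|<\frac1{16}$, and the sequences $2^k|c_k|$, $2^k|\alpha_k|$ and $2^{-k}/|\alpha_k|$ are bounded. By Lemma 5, a tame configuration is $k$-ready for every $k$. Its control inequalities survive all sufficiently small uniform changes of the $\log\alpha_j$ and $c_j$.

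Start with $t=0$ and a long word $w_0$, and steer from stage $0$, requesting $\sigma=2^{-j}$ for $\alpha_j$. This gives a tame configuration $\mathcal C_0$ with
$$|\alpha_j|\le2C_02^{-j},\qquad|c_j|\le3\mu_j\qquad(j\ge1).\tag6$$

## 5. Compositions of quadratic Hénon maps

Let $\mathcal R=H_{0,0}$, an isometry of order four, and let $h=H_{1,0}$. Let $\mathcal G$ be the group generated by $h$ and the affine maps of Jacobian one.

We use the following standard result [F, §4.8]. Suppose a holomorphic vector field lies in the Lie algebra generated by some complete holomorphic fields, and its flow exists up to time one on a compact set. Then its time-one map is a uniform limit there of compositions of flow maps of those fields.

The group $\mathcal G$ contains the flows of the Hamiltonians $l^n$, for every linear form $l$ and every $n\le3$. The Lie algebra they generate contains $x^2y$. Since $\{x^n,x^2y\}=nx^{n+1}$, it contains all powers of $x$. By $SL_2$-invariance it contains all powers of linear forms, and hence all polynomials. Subdividing time, we obtain:

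**(AL)** Consider a continuous path of polynomial Hamiltonians of bounded degree. Its time-one map is a uniform limit of elements of $\mathcal G$ on every compact set on which the flow exists.

In particular this applies to every polynomial shear. By Jung's theorem, every polynomial automorphism of Jacobian one is therefore a locally uniform limit of elements of $\mathcal G$.

Lemma 7 does not let us choose the $\alpha_j$ exactly. The next lemma shows that this does not matter.

**Lemma 8.** *Let $G$ be a polynomial automorphism of Jacobian one, let $Q\subset\mathbb C^2$ be compact, and let $\eta>0$. There are $m\geq1$, positive numbers $\sigma_1,\dots,\sigma_{11m}$ and a constant $C_1$ with the following property. Whenever each $|\alpha_j|$ is within a factor $2C_0$ of $\sigma_j$, there are $|c_j|\le C_1$ such that*
$$\|H_{\alpha_{11m},c_{11m}}\circ\dots\circ H_{\alpha_1,c_1}-G\|<\eta\quad\text{on }Q.$$
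*In each of the $m$ consecutive blocks of eleven indices, the $c_j$ depend only on the $\alpha_j$ of that block.*

*Proof.* Every element of $\mathcal G$ is a product of maps $g_2\circ h\circ g_1$, with $g_1,g_2$ affine of Jacobian one, because $h^{-1}$ has this form. So it suffices to treat $G=g_2\circ h\circ g_1$ with one block.

First, every affine map of Jacobian one is a composition of four maps $(sz+e-z',z)$, with coefficients that stay bounded when the affine map ranges over a compact set. Indeed, with $\mathsf M_s=\begin{pmatrix}s&-1\\1&0\end{pmatrix}$,
$$\mathsf M_{s_3}\mathsf M_{s_2}\mathsf M_{s_1}=\begin{pmatrix}*&1-s_2s_3\\s_1s_2-1&-s_2\end{pmatrix}.$$
This gives every matrix in $SL_2$ with nonzero lower right entry. Any matrix in $SL_2$ acquires that property after right multiplication by $\mathsf M_0^{-1}$ or $\mathsf M_1^{-1}$, uniformly on compact sets. The last two constants $e$ produce any translation.

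Take $\sigma_6=1$. Let $\Gamma=\operatorname{diag}(\chi,\chi^{-1})$ with $\chi^3\alpha_6=1$. Then $h=\Gamma\circ H_{\alpha_6,0}\circ\Gamma$, so
$$G=\mathcal R\circ(\mathcal R^{-1}g_2\Gamma)\circ H_{\alpha_6,0}\circ(\Gamma g_1\mathcal R^{-1})\circ\mathcal R .$$
Decompose the two bracketed maps as above. This writes $G$ as a composition of eleven maps. The sixth is $H_{\alpha_6,0}$. The others are $(s_jz+e_j-z',z)$, with $s_1=s_{11}=0$ and with coefficients bounded uniformly in $\alpha_6$.

Choose the ten remaining $\sigma_j$ so small that adding the terms $\alpha_jz^2$ changes the composition by less than $\eta$ on $Q$. With $s_6=e_6=0$, the new composition is $(z_1,z_0)\mapsto(z_{12},z_{11})$, where
$$z_{j+1}=\alpha_jz_j^2+s_jz_j+e_j-z_{j-1}.$$
Replace $z_j$ by $z_j+s_j/(2\alpha_j)$ for $2\le j\le10$. This leaves the composition unchanged and puts every step in the form $H_{\alpha_j,c_j}$, with bounded $c_j$. ∎

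**Lemma 9.** *Let $E$ be compact and polynomially convex, and let $Z$ be a finite set disjoint from $E$. Suppose $E\cup Z\subset\{\|p\|<R\}$, and let $\Lambda>1$. There is a polynomial automorphism $\Theta$ of Jacobian one such that*
$$\|\Theta\|<R\ \text{ on }E,\qquad\Theta(Z)\subset\{|x|>\Lambda R,\ |y|<R\}.\tag7$$

*Proof.* Adding finitely many points preserves polynomial convexity. So we may move the points of $Z$ one at a time, each time keeping a polynomially convex compact set $E'$ almost fixed.

Let $p=(x_0,y_0)\notin E'$. Choose a polynomial $g$ with $|g|<\frac12$ near $E'$ and $|g(p)|>1$. By the maximum principle, there is a smooth path $(x(s),y_0)$ in $\{|g|>1\}$ from $p$ to a point with $|x|>\Lambda R$. Consider the flow $\dot x=\partial_y\mathcal H_s$, $\dot y=-\partial_x\mathcal H_s$ of
$$\mathcal H_s(x,y)=x'(s)\,(y-y_0)\left(\frac{g(x,y)}{g(x(s),y_0)}\right)^n .$$
It moves $p$ along this path. For large $n$ it is arbitrarily close to the identity on $E'$. Apply (AL). ∎

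## 6. Trapping and expelling

For a tame configuration $\mathcal C$, let $\Omega(\mathcal C)$ be the set of points $p$ that follow $\mathcal C$ forever and satisfy $\sup_k\|\Phi_k(p)\|<\infty$.

Suppose that $p$ follows $\mathcal C$ up to $k$, that $\|\Phi_k(p)\|\le R\le M^k/2$, and that
$$\Sigma:=\sum_{j=k+1}^{l}\big(4R^2|\alpha_j|+|c_j|+\mu_j\big)\le R .$$
Then Lemma 6 and induction show that $p$ follows $\mathcal C$ up to $l$, and
$$\|\mathcal R^{-l}\Phi_l(p)-\mathcal R^{-k}\Phi_k(p)\|\le\Sigma .\tag8$$

**Lemma 10.** *Let $\mathcal C$ be tame. Then $\Omega(\mathcal C)$ is open, and on it $\Phi_{4k}$ converges locally uniformly to a map $\Phi$. Moreover, there are polynomial automorphisms $\Psi_k$ of Jacobian $\ell_0^{-3}$ such that $\Psi_{4k}^{-1}\circ\Phi\to\mathrm{id}$ locally uniformly on $\Omega(\mathcal C)$.*

*Proof.* Openness and convergence follow from (8), since for fixed $R$ the series defining $\Sigma$ converges.

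Choose a polynomial $g_k$ within $2^{-k}|\nu_{k+1}|$ of $Y_{w_k}(\cdot,\zeta_k)$ on $D_{k+1}$. Put
$$\Pi_k(x,y)=\left(\frac{x-\zeta_{k+1}}{\ell_{k+1}},\ \frac{b\,(y-g_k(x))}{\nu_{k+1}}\right),\qquad\Psi_k=\Pi_k\circ f^{n_{k+1}-1}.$$
By (2) and Lemma 3(b),(c), $\Psi_k-\Phi_k\to0$ locally uniformly on $\Omega(\mathcal C)$. Since $\ell_{k+1}\nu_{k+1}=b^{n_{k+1}-n_k}\ell_k\nu_k$, the Jacobian of $\Psi_k$ is $\ell_0^{-3}$.

Hence $\Psi_{4k}\to\Phi$, and $\Phi$ is locally biholomorphic. So, for each $\eta>0$ and all large $k$, the point $\Phi(p)$ lies in the $\Psi_{4k}$-image of the $\eta$-ball about $p$, locally uniformly in $p$. This is the last assertion. ∎

**Proposition 11.** *There is $\delta_0>0$, depending only on the family, with the following property. Let $\mathcal C$ be tame with parameter $t$. Let $E\subset\Omega(\mathcal C)$ be compact and polynomially convex, and let $Z\subset\Omega(\mathcal C)\setminus E$ be finite. Then there is a compact neighborhood $U$ of $E$, and there are tame configurations $\mathcal C'$ with parameters $t'$ arbitrarily close to $t$, such that $U\subset\Omega(\mathcal C')$ and*
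$$\sup_{n\ge0}\|f_{t'}^n(p)-f_{t'}^n(p')\|>\delta_0\qquad\text{for all }p\in U,\ p'\in Z.\tag9$$

*Proof.* **Step 1: the target automorphism.** Apply Lemma 9 with $\Lambda=2^{10}C_0^2$, and multiply $\Theta$ and $R$ by $\ell_0^{-3/2}$. We obtain $\Theta$ of Jacobian $\ell_0^{-3}$ satisfying (7), and we may assume $R\ge1$. Choose a compact neighborhood $U\subset\Omega(\mathcal C)$ of $E$ on which $\|\Theta\|<R$.

Let $G=\Theta\circ\Psi_{4l}^{-1}$, which has Jacobian one. By Lemma 10, for $l$ large, $G\circ\Phi$ satisfies the strict inequalities (7) with $U$ in place of $E$. Apply Lemma 8 to $G$, on a compact neighborhood of $\Phi(U\cup Z)$, with $\eta$ less than half the margin in these inequalities. This gives $m$, the $\sigma_j$ and $C_1$.

**Step 2: the new configuration.** Let $k$ be a large multiple of $4$, and put $k'=k+11m$. Steer $\mathcal C$ from stage $k$ as follows.

- In the first $11m$ extensions, request $\sigma_1,\dots,\sigma_{11m}$. After each block of eleven, tune its $c_j$ to the values given by Lemma 8.
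- For $\alpha_{k'+j}$ with $j\ge1$, request $\sigma=2^{-j}/(16C_0R)$.

These requests have bounds independent of $k$, and the old data change by at most $3\mu_k$. So for large $k$ the steering can be carried out, and the limit $\mathcal C'$ is tame. We denote its data by primes. We have $\|t'-t\|\le3\mu_k$ and, for $j\geq1$,
$$\frac{2^{-j}}{32C_0^2R}\le|\alpha'_{k'+j}|\le\frac{2^{-j}}{8R},\qquad|c'_{k'+j}|\le3\mu_{k'+j}.\tag{10}$$

We claim that $U\cup Z$ follows $\mathcal C'$ up to $k$, and that $\Phi'_k\to\Phi$ uniformly on $U\cup Z$ as $k\to\infty$. Fix a large multiple $k_1$ of $4$. For $k>k_1$ the words up to index $k_1$ are unchanged, and the parameter, centers and scales converge to those of $\mathcal C$. So $U\cup Z$ follows $\mathcal C'$ up to $k_1$ for large $k$, and $\Phi'_{k_1}\to\Phi_{k_1}$ there. For $k_1<j\le k$ we have $|\alpha'_j|\le2|\alpha_j|$ and $|c_j'|\le|c_j|+3\mu_k$. Since $k\mu_k\to0$, estimate (8) makes $\Phi'_k-\Phi'_{k_1}$ as small as we like when $k_1$ is large. This proves the claim.

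Now apply Lemma 6 to the next $11m$ steps. Their coefficients lie in a fixed bounded set, and they differ from those used in Lemma 8 by amounts that tend to $0$ as $k\to\infty$. So for large $k$ the set $U\cup Z$ follows $\mathcal C'$ up to $k'$, and
$$\|\Phi'_{k'}\|<R\ \text{ on }U,\qquad\Phi'_{k'}(Z)\subset\{|z|>\Lambda R,\ |z'|<R\}.$$

**Step 3: $U$ is trapped.** By (10), $\sum_{j>k'}4R^2|\alpha'_j|\le R/2$. So (8) gives $U\subset\Omega(\mathcal C')$, and $\|\Phi'_j\|\le2R$ on $U$ for all $j\ge k'$.

**Step 4: $Z$ is expelled.** Suppose that $p'\in Z$ follows $\mathcal C'$ forever. Let $v_j$ be the modulus of its rescaled coordinate of index $k'+j$, and put $u_j=2^{-j}v_j/(32C_0^2R)$. Then $u_1\ge16$ and $v_1\ge\max(v_0,1)$.

If $u_j\ge16$ and $v_j\ge\max(v_{j-1},1)$, then (4) and (10) give
$$v_{j+1}\ge\frac{0.99u_j-2.01}{1.01}\,v_j\ge\tfrac12u_jv_j,\qquad\text{and hence}\qquad u_{j+1}\ge\tfrac14u_j^2 .$$
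By induction $v_j\ge u_j\ge4^{2^{j-1}}$. On the other hand, $\xi_{k'+j}$ and $\zeta'_{k'+j}$ both lie in $D_{k'+j}$, so Lemma 5 gives
$$\log v_j\le L'_{k'+j}\le(2-1/\kappa)^jL'_{k'} .$$
This is a contradiction for large $j$. So for some $j>k'$, the point $p'$ follows $\mathcal C'$ up to $j-1$ but not up to $j$.

Every $p\in U$ satisfies the conditions of index $j$ with a uniform margin. Indeed, by Lemma 3(a), the points that define its itinerary lie within $O(\epsilon)$ of the sets $\phi_a(S)\times\frac34\mathbb D$. By Step 3, $\xi_{j+1}(p)$ lies in the concentric half of $D_{j+1}$. Since $p'$ violates one of these conditions, (9) holds with $\delta_0$ depending only on $\rho$, $S^+$ and the $D_i$. ∎

## 7. Proofs of the theorems

Let $t^0$ be the parameter of the configuration $\mathcal C_0$ from §4.

**Proposition 12.** *For $t$ near $t^0$, let $E_t$ be nonempty compact polynomially convex sets, upper semicontinuous in $t$, with $E_{t^0}\subset\Omega(\mathcal C_0)$. Assume either that $E_t$ is independent of $t$, or that every $E_t$ has empty interior. Then there are parameters $t$ arbitrarily close to $t^0$ such that $E_t\subset K^+(f_t)$ and $\partial E_t\subset J^+(f_t)$.*

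*Proof.* All forward orbits that follow some configuration forever stay in one bounded open set $\mathcal W$. We construct tame configurations $\mathcal C_m$ with parameters $t^m$ and $E_{t^m}\subset\Omega(\mathcal C_m)$. We also construct nested closed balls $W_m$ centered at $t^m$. Let $W_0$ be any small ball about $t^0$.

Given $\mathcal C_m$ and $W_m$, choose a finite set $Z_m\subset\Omega(\mathcal C_m)\setminus E_{t^m}$ that comes within $2^{-m}$ of every point of $\partial E_{t^m}$. Apply Proposition 11. Shrink the resulting neighborhood $U_m$ so that it lies within $2^{-m}$ of $E_{t^m}$. Choose $\mathcal C_{m+1}$ with $t^{m+1}\in\operatorname{int}W_m$ so close to $t^m$ that $E_{t^{m+1}}\subset\operatorname{int}U_m$.

By compactness we can choose $W_{m+1}\subset W_m$ so small that every $t\in W_{m+1}$ satisfies:

1. $E_t\subset U_m$;
2. $f_t^n(U_m)\subset\mathcal W$ for $0\le n\le m$;
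3. inequality (9) holds for $f_t$, $U_m$ and $Z_m$.

Take $t\in\bigcap_mW_m$. Properties 1 and 2 give $E_t\subset K^+(f_t)$.

Let $p\in\partial E_t$. Under either assumption on the sets $E_t$, the point $p$ is within $2^{-m}$ of $\partial E_{t^m}$, and so within $2^{1-m}$ of $Z_m$, for every $m$. By property 3, the iterates of $f_t$ are not equicontinuous at $p$. Hence $p\in J^+(f_t)$. ∎

In the configuration $\mathcal C_0$, let $p_*=(X_{w_0}(\zeta_1,\zeta_0),\zeta_0)$. By (3), it lies on the graph of $\upsilon_{t^0}$. It follows $\mathcal C_0$ up to $0$, and $\Phi_0(p_*)=0$. As long as $\|\Phi_{k-1}(p_*)\|\le1$, Lemma 6 and (6) give
$$\|\Phi_k(p_*)\|\le(1+|\alpha_k|)\|\Phi_{k-1}(p_*)\|+4\mu_k .$$
Thus $\|\Phi_k(p_*)\|\le4e^{2C_0}\sum_j\mu_j<1$ for all $k$, and $p_*\in\Omega(\mathcal C_0)$. Fix an open Euclidean ball $\mathbb B$ about $p_*$ with $\overline{\mathbb B}\subset\Omega(\mathcal C_0)$.

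**Proof of Theorem A.** Let $|b|<1$ and put $E_t=K^-(f_t)\cap\overline{\mathbb B}$. These sets are polynomially convex, have empty interior, and are upper semicontinuous in $t$. For $t$ near $t^0$ they meet $\mathbb B$, because the graph of $\upsilon_t$ does. Proposition 12 gives a map $f=f_t$ with
$$\emptyset\ne J^-\cap\mathbb B\subset J^+ .$$
In particular $J\cap\mathbb B\neq\emptyset$.

Suppose that $\mathbb B$ contains a saddle periodic point $q$. A neighborhood of $q$ in its unstable manifold then lies in $K^-\cap\mathbb B\subset K^+$. By invariance, the whole unstable manifold lies in the compact set $K^+\cap K^-$. It is an immersed copy of $\mathbb C$, so this contradicts Liouville's theorem. Therefore $J^*\cap\mathbb B=\emptyset$, and $J\ne J^*$.

Finally, exchanging the coordinates conjugates $f^{-1}$ to $(P_t(x)/b-y/b,\,x)$, which has Jacobian $1/b$. The sets $J$ and $J^*$ are the same for $f$ and $f^{-1}$. This gives the case $|b|>1$. ∎

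**Proof of Theorem B.** Choose $s>0$ with $p_*+sE\subset\mathbb B$, and apply Proposition 12 to this constant family. Conjugating the resulting map by the homothety of ratio $s$ preserves the form $(P(x)-by,x)$. It gives $E'\subset K^+$ and $\partial E'\subset J^+$ for $E'=p_*/s+E$.

A component of $\operatorname{int}E'$ lies in $\operatorname{int}K^+$ and has its boundary in $J^+$, so it is a Fatou component. It has finite positive volume, and $f$ multiplies volume by $|b|^2<1$, so it is not periodic. ∎
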